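# Reed–Muller codes of constant codegree achieve capacity on the binary symmetric channel

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $r\ge3$, the code $\mathrm{RM}(m-r-1,m)$ corrects $(1-o(1))\,m^{r-1}/r!$ random errors. This is the Shannon limit, including the constant; the previous bound was about its square root. This settles, for constant codegree, the high-rate problem left open by Abbe, Shpilka and Wigderson. As a consequence, the covering radius of $\mathrm{RM}(r,m)$ is at most $2^{m-1}-(1-o(1))\sqrt{m^{r-1}/r!}\;2^{m/2}$, which improves the second term of the Carlet–Mesnager bound by an unbounded factor.

## 1. Introduction

Let $\mathrm{RM}(r,m)$ be the binary Reed–Muller code of order $r$ and length $N=2^m$, and let $\rho(r,m)$ be its covering radius. Put
$$D(m)=\sum_{j\le r}\binom mj,\qquad t^*(m)=\frac{m^{r-1}}{r!}.$$
The dual code $\mathrm{RM}(m-r-1,m)$ has $D(m)$ parity checks. For fixed $r$, each error position carries about $m$ bits, so this code can correct at most about $D(m)/m\sim t^*(m)$ random errors.

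### Previous results

Abbe, Shpilka and Wigderson [1] studied four regimes: low and high rate, for erasures and for errors. They proved that Reed–Muller codes achieve capacity in three of them. In the fourth, errors at rate $R\to1$, achieving capacity means decoding on the binary symmetric channel $\mathrm{BSC}(p)$ whenever the binary entropy of $p$ is at most $(1-\varepsilon)(1-R)$.

There they showed that $\mathrm{RM}(m-r-1,m)$ corrects
$$(1-o(1))\binom{m}{\le\lfloor (r-1)/2\rfloor}$$
random errors. Efficient decoders for this many errors were given in [2, 3]. To my knowledge, no better bound was known for fixed $r$, even for maximum-likelihood decoding. The later capacity theorems [4, 5, 6] concern constant rate and a fixed channel, and do not cover this regime.

For fixed $r\ge2$, the best asymptotic upper bound on the covering radius that I know is due to Carlet and Mesnager [7]:
$$\rho(r,m)\le 2^{m-1}-\tfrac{\sqrt{15}}2(1+\sqrt2)^{r-2}\,2^{m/2}+O(m^{r-2}).$$

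### New results

Call $A\subseteq\mathbb F_2^m$ *correctable* if its indicator is the unique word of minimum weight in its coset of $\mathrm{RM}(m-r-1,m)$.

**Theorem 1.** *Fix $r\ge3$ and $\varepsilon>0$. A uniformly random $t$-subset of $\mathbb F_2^m$ is correctable*

- *with probability $1-2^{-\Omega(m)}$ if $t\le(1-\varepsilon)t^*(m)$;*
- *with probability $o(1)$ if $t\ge(1+\varepsilon)t^*(m)$.*

*In particular, $\mathrm{RM}(m-r-1,m)$ achieves capacity on the BSC in the sense of [1].*

For example, $\mathrm{RM}(m-4,m)$ corrects about $m^2/6$ random errors, where the previous bound was about $m$. The hypothesis $r\ge3$ is necessary. For $r\le2$, any four points lie in a three-dimensional flat, which is a codeword of weight eight, so no four-point set is correctable.

**Theorem 2.** *For fixed $r\ge3$,*
$$\rho(r,m)\le 2^{m-1}-(1-o(1))\sqrt{m^{r-1}/r!}\;\,2^{m/2}.$$

The sphere-covering bound is $\rho(r,m)\ge2^{m-1}-O(m^{r/2}2^{m/2})$. So the gap in the second term drops from a factor $m^{r/2}$ to $m^{1/2}$. I do not close this last gap. I also do not treat growing $r$ or give an efficient decoder.

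### Method

The proof shares its moment viewpoint with the moment-controlled slicing with which Zhao and Wu [8] prove $\rho(3,8)=56$. They describe a word by its binary moments and read higher moments as lower moments of slices. They carry a marked point through changes of coordinates, and they locate error points by consistency between overlapping lower-dimensional views.

I apply the moment viewpoint to a random error pattern; the marked point and linear projections below loosely resemble their marked point and views. No theorem or computation of [8] is needed. There are four steps.

1. Slicing shows that below capacity the moments carry $\Omega(m)$ bits about each error point (§3).
2. A marked point shows that either one error point can be guessed, or long sums of error points are partly predictable (§4).
3. In the second case the moments almost determine the errors, so again one point can be guessed (§5).
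4. Combining the guesses from all projections recovers every error point (§6).

Combining several looks at a coordinate is an idea from [4, 5]. The polynomial Freiman–Ruzsa theorem was applied to Reed–Muller codes, in a different way, in [6].

## 2. Preliminaries

Logarithms are binary, $\mathbb F=\mathbb F_2$, and $r\ge3$ is fixed. For a $t\times n$ matrix $E$ with rows $x_1,\dots,x_t$, its *syndrome* is the vector of moments
$$S(E)=\Big(\sum_{j=1}^t\prod_{i\in A}x_{ji}\Big)_{A\subseteq[n],\,|A|\le r}\in\mathbb F^{D(n)} .$$
Two sets lie in the same coset of $\mathrm{RM}(n-r-1,n)$ exactly when their syndromes agree.

The syndrome is symmetric and additive in the rows. For any matrix $\pi$ with $n$ rows, $S(E\pi)$ is a linear function of $S(E)$. If $\pi$ is $n\times(n-k)$ of full rank, this linear map is onto, so its kernel has dimension
$$D(n)-D(n-k)=O(kn^{r-1}).\tag{1}$$

Let $E$ be uniform and write $S=S(E)$. Let $\mu_s$ be the law of $x_1$ given $S=s$; all rows have this same conditional law. Define
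$$h_L(t,n)=H(x_1+\dots+x_L\mid S),\qquad i(t,n)=I(x_1;S),\qquad g(t,n)=\mathbb E\max_z\mu_S(z).$$
Thus $g$ is the best probability of guessing $x_1$ from $S$, and $g\ge2^{-h_1}$.

An observer can add independent random rows to the syndrome. Hence $h_L$ is nondecreasing in $t$, while $i$ and $g$ are nonincreasing. Revealing $j$ other rows replaces $t$ by $t-j$. In particular,
$$H(E\mid S)=\sum_{j=1}^t h_1(j,n).\tag{2}$$

We use one elementary estimate twice. Suppose a law $P$ has density $f$ with respect to another law, and $\mathbb E_P\log f\le e$. The negative part of $\log f$ has $P$-mean at most $1$, so for $A>1$,
$$P(f>A)\le\frac{e+1}{\log A},\qquad P(f<1/A)\le\frac1A.\tag{3}$$

We need two deep results. The first is the matrix form of the Grassmann expansion theorem of Khot, Minzer and Safra [9], as given by the small-set expansion theorem of Ellis, Kindler and Lifshitz [10].

**Theorem A.** *For each $\eta>0$ there are $d$ and $\theta>0$ such that the following holds for binary matrices of any size. Let $\mathcal B$ be a nonempty set of matrices. Suppose that adding a uniform rank-one matrix to a uniform element of $\mathcal B$ gives an element of $\mathcal B$ with probability at least $\eta$. Then there are a matrix $X_0$ and subspaces $\Xi,U$, with $\dim\Xi+\dim U\le d$, such that $\mathcal B$ has density at least $\theta$ in*
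$$\{X:\ X\xi=X_0\xi\ \ (\xi\in\Xi),\quad u^{\mathsf T}X=u^{\mathsf T}X_0\ \ (u\in U)\}.$$

The second is the entropic polynomial Freiman–Ruzsa theorem of Gowers, Green, Manners and Tao [11], applied to two equal laws.

**Theorem B.** *Let $\nu$ be a law on $\mathbb F^n$ and put $\Delta=H(\nu*\nu)-H(\nu)$. Some subspace $K$ satisfies $2H(\nu\bmod K)+\dim K-H(\nu)\le11\Delta$.*

Since $H(\nu)\le H(\nu\bmod K)+\dim K$, this gives
$$H(\nu\bmod K)\le11\Delta,\qquad \dim K\le H(\nu)+11\Delta.\tag{4}$$

**Convention.** In §§3–5, $n$ is sufficiently large and $t=\Theta(n^{r-1})$. In particular $t=\Omega(n^2)$, because $r\ge3$. Implied constants may depend on all fixed parameters.

## 3. Slicing gives weak information

**Proposition 3.** *If $t\le(1-\varepsilon)t^*(n)$, then $i(t,n)\ge\delta n$, where $\delta=\varepsilon/(2^{r+1}r!)$.*

*Proof.* Write $S_j$ for the syndrome of $j$ uniform rows, and put $T=2^rn^{r-1}$.

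A nonzero Boolean polynomial of degree at most $r-1$ is nonzero on at least a $2^{1-r}$ fraction of the points. So the probability that some such polynomial in the first $n-1$ variables vanishes on $T$ uniform rows is at most
$$2^{n^{r-1}}(1-2^{1-r})^T=o(1).$$

The moments whose largest index is $k$ are the moments of order at most $r-1$, in the first $k-1$ coordinates, of the slice $\{j:x_{jk}=1\}$. Given the first $k-1$ columns, they are linear forms in column $k$. These forms are linearly independent unless a polynomial as above vanishes on all rows. The chain rule over $k$ gives $H(S_T)\ge(1-o(1))n^r/r!$.

Now $i(j,n)=H(S_j)-H(S_{j-1})$ is nonincreasing in $j$, and $H(S_t)\le tn$. Hence
$$T\,i(t,n)\ge H(S_T)-H(S_t)\ge(\varepsilon-o(1))\,n^r/r!.\qquad\square$$

## 4. A marked point and long sums

**Proposition 4.** *For all $\delta,C>0$ there is $\kappa>0$ such that the following holds for all fixed $\gamma>0$ and $L\ge1$. Suppose*
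$$i(t+n,n)\ge\delta n,\qquad i(t,n)-i(t,n-1)\le C,\qquad g(t,n)\le2^{-\gamma n}.$$
*Then $h_L(t',n')\le(1-\kappa)n'$ for some $t'=t-o(t)$ and some $n'\le n$ with $n'=n-O(1)$.*

It is essential that $\kappa$ does not depend on $L$.

*Proof.* **Step 1: the marked point.** Let $E'$ consist of $n$ extra independent uniform rows, and put $S^\sharp=S(E)+S(E')$. Define the list
$$Y(s)=\{z:\ \Pr(x_1=z\mid S^\sharp=s)\ge2^{-n+\delta n/2}\}.$$
Then $|Y(s)|\le2^{n-\delta n/2}$. The log-likelihood ratio defining $i(t+n,n)$ is at most $n$ and has mean at least $\delta n$. Hence $\Pr(x_1\in Y(S^\sharp))\ge\delta/2$.

Given $E$, draw a point $z$ from $\mu_{S(E)}$. Let $X=(z;E)$ be the $(t+1)\times n$ matrix with $z$ as row $0$. Its law $P$ has density
$$\Lambda(X)=2^n\mu_{S(E)}(z)$$
with respect to the uniform law. The pair $(z,S(E))$ has the same law as $(x_1,S(E))$.

Let $\mathcal G$ be the set of $X$ satisfying the following conditions.

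- **(G1)** $\Pr_{E'}\big(z\in Y(S(E)+S(E'))\big)\ge\delta/4$.
- **(G2)** $\big|\sum_{j=1}^t(-1)^{x_j\xi}\big|\le tn^{-1/4}$ for all nonzero $\xi\in\mathbb F^n$.
- **(G3)** $z$ is not a sum of at most $\sqrt n$ rows of $E$, the empty sum included.

Condition (G1) has probability at least $\delta/4$. By Hoeffding's inequality, (G2) fails with probability at most $2^{n+1}e^{-t/(2\sqrt n)}=o(1)$. Condition (G3) fails with probability at most $(t+1)^{\sqrt n}g(t,n)=o(1)$. So $P(\mathcal G)\ge\delta/5$.

Both $\Lambda$ and $\mathcal G$ are invariant under right multiplication by $\mathrm{GL}_n(\mathbb F)$.

**Step 2: a non-expanding set.** A superscript minus denotes deletion of the last column. Let $\Lambda^-$ be the density of $X^-$. Since $S(E^-)$ is a function of $S(E)$,
$$\mathbb E_P\log\Lambda^-=I(z^-;E^-)\ge I(z^-;S(E^-))=i(t,n-1).$$
Also $\mathbb E_P\log\Lambda=i(t,n)$. So the conditional density $f=\Lambda/\Lambda^-$ of the last column has $\mathbb E_P\log f\le C$. By (3), there is $A=A(\delta,C)$ such that
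$$\mathcal G'=\mathcal G\cap\{1/A\le f\le A\}\quad\text{satisfies}\quad P(\mathcal G')\ge\delta/10.$$

For $\ell\in\mathbb Z$, put
$$\mathcal G_\ell=\mathcal G\cap\{2^\ell\le\Lambda<2^{\ell+1}\},\qquad p_\ell=P(\mathcal G'\cap\mathcal G_\ell\mid X^-).$$
For each $X^-$, at most $2\log A+2$ of the $p_\ell$ are nonzero. Obtain $\tilde X$ from $X$ by resampling the last column uniformly. Given $X^-$, it lies in $\mathcal G_\ell$ with probability at least $p_\ell/A$. By Cauchy–Schwarz,
$$\sum_\ell\Pr(X,\tilde X\in\mathcal G_\ell)\ge\frac1A\,\mathbb E\sum_\ell p_\ell^2\ge\frac{(\delta/10)^2}{A(2\log A+2)}=:4\eta .$$

Hence some $\mathcal B=\mathcal G_\ell$ has $\Pr(\tilde X\in\mathcal B\mid X\in\mathcal B)\ge4\eta$. The density $\Lambda$ varies by a factor of at most two on $\mathcal B$. So this probability is at least $2\eta$ when $X$ is uniform on $\mathcal B$.

Resampling adds $ve_n^{\mathsf T}$ with $v$ uniform. By invariance, $e_n$ may be replaced by any nonzero vector. The case $v=0$ has probability $o(1)$. Thus Theorem A applies to $\mathcal B$, with $d$ and $\theta$ depending only on $\delta$ and $C$.

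**Step 3: homogeneous constraints.** By invariance, assume that $\Xi$ is spanned by the first $a$ basis vectors. Put $U_0=\{u\in U:u^{\mathsf T}X_0=0\}$. Let $Z$ be the set of matrices that agree with $X_0$ in the first $a$ columns and satisfy $u^{\mathsf T}X=0$ for all $u\in U_0$. We claim that $\mathcal B$ has density at least $\theta/2$ in $Z$.

Let $u_1,\dots,u_l$ be a basis of a complement of $U_0$ in $U$. Partition $Z$ into cells according to the tuple $(u_1^{\mathsf T}X,\dots,u_l^{\mathsf T}X)$. This tuple is linearly independent for $X_0$, and for a $1-o(1)$ fraction of $Z$.

Two independent tuples with the same first $a$ coordinates are related by an element of $\mathrm{GL}_n(\mathbb F)$ that preserves the first $a$ coordinates of every vector. To see this, extend both tuples by a common minimal set of vectors so that their projections span $\mathbb F^a$. Then complete each to a basis using vectors with zero projection.

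So all cells with an independent tuple have the same $\mathcal B$-density, which is at least $\theta$. This proves the claim.

**Step 4: colours and labels.** From now on, $X$ is uniform on $Z$. Append $E'$ as rows $t+1,\dots,t+n$. Call the first $a$ coordinates of a row its *colour*. Write $y_j\in\mathbb F^{n'}$, where $n'=n-a$, for the remaining coordinates of row $j$.

Since $Z$ meets $\mathcal G$, condition (G2) shows that each colour occurs $\Omega(t)$ times. By (G1), $\Pr(z\in Y(S^\sharp))\ge\theta\delta/8$. We can therefore fix the colours of the extra rows so that each colour occurs $\Omega(n)$ times among them and
$$\Pr(z\in Y(S^\sharp))\ge\omega:=\theta\delta/16.\tag{5}$$

Let $b=\dim U_0$, and take a matrix whose rows form a basis of $U_0$. Call its columns $\lambda_0,\dots,\lambda_t\in\mathbb F^b$ the *labels*. Give the extra rows label $0$. Then $y_0,\dots,y_{t+n}$ are uniform subject to
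$$\sum_j\lambda_j\otimes y_j=0.$$
Since $Z$ meets $\mathcal G$, condition (G3) gives:

$(*)$ Every $u\in U_0$ whose coordinate $0$ equals $1$ has more than $\sqrt n$ other nonzero coordinates.

In particular, $\lambda_1,\dots,\lambda_t$ span $\mathbb F^b$. Choose $B\subseteq[t]$ indexing a basis, and put
$$V=[t+n]\setminus B,\qquad\sigma=\sum_{j\in V}\lambda_j\otimes y_j.$$
Then $y_0$ and the $y_j$ with $j\in V$ are independent and uniform. The rows in $B$ are determined by $\lambda_0\otimes y_0+\sigma$.

By (5) and the bound on $|Y|$, we have $H(y_0\mid S^\sharp)\le1+n-\omega\delta n/2$. Hence
$$I(y_0;S^\sharp)\ge\omega\delta n/4.\tag{6}$$

Partition $V$ into at most $2^d$ *classes* according to colour and label.

- A class is *small* if it has fewer than $L$ elements.
- In each colour, choose a largest class and call it *main*. It has $\Omega(t)$ elements.
- The remaining classes are *active*.

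Let $S^+$ consist of the syndrome of the full rows indexed by $V$, together with the sum of the $y_j$, $j\in V$, in each colour. Let $\Phi$ consist of $S^+$ and all $y_j$ in small classes.

For an active class $Q$, put $\sigma_Q=\sum_{j\in Q}y_j$. Let $\lambda'_Q$ be its label plus the label of the main class of its colour. Then
$$\sigma=\sum_{Q\text{ active}}\lambda'_Q\otimes\sigma_Q+(\text{a function of }\Phi).\tag{7}$$

Let $W$ be the span of the $\lambda'_Q$. Because of the extra rows, the class with label $0$ in each colour is main or active. Hence $W$ contains the label of every main class, and therefore the label of every active class.

It follows that $\lambda_0\in W$. Otherwise, a functional vanishing on $W$ but not on $\lambda_0$ would give a vector of $U_0$ with coordinate $0$ equal to $1$ and at most $d+2^dL$ other nonzero coordinates. This contradicts $(*)$.

**Step 5: a class sum is predictable.** Let $q$ be the number of active classes. The syndrome $S^\sharp$ is a function of $\Phi$ and $\lambda_0\otimes y_0+\sigma$. Given $\Phi$, the latter lies in a known coset of $W\otimes\mathbb F^{n'}$. Also $y_0$ is independent of $(\Phi,\sigma)$. Therefore
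$$I(y_0;S^\sharp)\le n'\dim W-H(\sigma\mid\Phi)\le qn'-H\big((\sigma_Q)_Q\mid\Phi\big).$$
The second inequality holds because the linear map in (7) is onto $W\otimes\mathbb F^{n'}$.

Put $\kappa=\omega\delta/2^{d+3}$, and order the active classes by increasing size. By (6) and the chain rule, some active $Q$ satisfies
$$H(\sigma_Q\mid\Phi,\ \text{sums of the earlier active classes})\le n'-2\kappa n.\tag{8}$$

We claim that $|Q|<2n$. Otherwise, pair $2n$ indices of $Q$ with distinct indices of the main class of the same colour. Condition on the unordered pairs of values, and on all other $y_j$ with $j\in V$. This determines everything conditioned on in (8).

Under this conditioning, $\sigma_Q$ is uniform on a coset of the span of the $2n$ pair differences. That span is $\mathbb F^{n'}$ with probability at least $1-2^{-n}$. So the entropy in (8) is at least $n'-1$, a contradiction.

Let $R$ be the union of the small classes, the earlier active classes, and all but $L$ indices of $Q$. Then $|R|=O(n)$. For the remaining indices $j_1,\dots,j_L$ of $Q$, (8) gives
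$$H(y_{j_1}+\dots+y_{j_L}\mid S^+,y_R)\le n'-2\kappa n.\tag{9}$$

**Step 6: removing the colours.** The variable $S^+$ is symmetric within each colour. So (9) holds for any $L$ indices of $V\setminus R$ with the colour of $Q$. Take $M=\lceil t/\sqrt n\rceil$ disjoint such $L$-tuples, with sums $s_1,\dots,s_M$.

By (1), $S^+$ consists of the $n'$-dimensional syndrome $S(y_V)$ and $O(t)$ further bits. Thus
$$H(s_1,\dots,s_M\mid S(y_V),y_R)\le M(n'-2\kappa n)+O(t).$$
Apply the chain rule, revealing the rows of all earlier tuples. The left side is at least $M\,h_L(t',n')$, where $t'=|V|-|R|-ML=t-o(t)$. Hence
$$h_L(t',n')\le n'-2\kappa n+O(\sqrt n)\le(1-\kappa)n'.\qquad\square$$

## 5. From long sums to almost all the information

Theorem B will produce a subspace that depends on the syndrome. The next lemma lets us treat that subspace as fixed. Its proof combines leftover hashing, due to Impagliazzo, Levin and Luby, with a sequential coupling in the style of Marton. Reduction of a matrix modulo $K$ is taken row by row.

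**Lemma 5.** *Let $E$ be a uniform $t\times n$ matrix, and let $E'$ be any random $t\times n$ matrix with $H(E')=tn-e$. For every subspace $K\le\mathbb F^n$,*
$$H(E'\bmod K\mid S(E'))\ge\frac{\operatorname{codim}K}{n}\,H(E\mid S(E))-O\big(\sqrt n\,(t+e)\big).$$

*Proof.* Put $k=\lceil\sqrt n\rceil$, and let $\pi$ be a uniform $n\times(n-k)$ matrix of full rank.

First consider a law $\nu$ on $\mathbb F^n$ with entropy $n-e_0$. By (3), the points with $2^n\nu>2^{k/2}$ have mass at most $2(e_0+1)/k$. Let $\nu'$ be the restriction of $\nu$ to the other points, and put $\hat\nu'(\xi)=\sum_x\nu'(x)(-1)^{x\xi}$.

A nonzero $\xi$ lies in the column space of $\pi$ with probability at most $2^{-k}$. By Parseval,
$$\mathbb E_\pi\sum_{0\ne\xi\in\operatorname{col}\pi}\hat\nu'(\xi)^2\le2^{n-k}\sum_x\nu'(x)^2\le2^{-k/2}.$$
By Cauchy–Schwarz, the image of $\nu'$ under $\pi$ has expected $\ell^1$-distance at most $2^{-k/4}$ from the constant function of the same mass. So the image of $\nu$ has expected total variation distance $O((e_0+1)/k)$ from uniform.

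Apply this to the law of each row $x'_j$ given the earlier rows. The expected values of $e_0$ sum to $e$. Fix a $\pi$ for which the expected distances sum to $O((t+e)/k)$.

Now couple $E$ and $E'$ row by row. Given the past, let $x_j$ be uniform, and let $x_j\pi=x'_j\pi$ with the largest possible probability. Then $E$ is uniform. Call $j$ *bad* if $x_j\pi\ne x'_j\pi$. The expected number of bad indices is $O((t+e)/k)$.

Put $\Delta=(E+E',\,S(E)+S(E'))$. The bad indices and both versions of their rows determine $(E+E')\pi$ and $S(E\pi)+S(E'\pi)$. By (1), a further $O(kt)$ bits determine $\Delta$. Therefore
$$H(\Delta)\le t+O\big(n(t+e)/k\big)+O(kt)=O\big(\sqrt n\,(t+e)\big).$$
Given $\Delta$, the two syndromes determine each other, as do the two matrices modulo $K$. So
$$H(E\bmod K\mid S(E))\le H(E'\bmod K\mid S(E'))+H(\Delta).$$

By $\mathrm{GL}_n$-invariance, the left side is the conditional entropy of any $\operatorname{codim}K$ columns of $E$. By submodularity, this is a concave function of the number of columns. It is therefore at least $(\operatorname{codim}K/n)\,H(E\mid S(E))$. $\square$

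**Proposition 6.** *For all $\kappa,\gamma>0$ there is $L$ with the following property. If $h_L(t,n)\le(1-\kappa)n$, then for some $t'=t-o(t)$, a uniform $t'\times n$ matrix $E$ satisfies $H(E\mid S(E))\le\gamma tn$.*

*Proof.* Take $L=2^M$, where $M\ge44/\kappa$ and $M\ge44/(\kappa\gamma)$.

We first use the standard pinning argument, as in work of Montanari and of Raghavendra and Tan. Since $0\le h_1\le n$, there is $t'\le t$ with $t'=t-O(n^{3/2})$ and
$$h_1(t',n)-h_1(t'-L,n)\le n^{-1/2}.$$
Work with $t'$ rows. The mean relative entropy of the law of $(x_1,\dots,x_L)$ given $S$, with respect to $\mu_S^{\otimes L}$, is
$$L\,h_1(t',n)-\sum_{j=0}^{L-1}h_1(t'-j,n)=o(1).$$
By Pinsker's inequality, the mean total variation distance is $o(1)$. Laws on $\mathbb F^n$ at distance $\tau$ have entropies differing by at most $1+\tau n$. Hence
$$\mathbb E\,H(\mu_S^{*L})\le h_L(t',n)+o(n)\le(1-\kappa+o(1))n.$$

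The numbers $\mathbb E\,H(\mu_S^{*2^j})$, $0\le j\le M$, are nondecreasing and lie in $[0,n]$. So for some $j<M$, the law $\nu_S=\mu_S^{*2^j}$ satisfies
$$\mathbb E\,[H(\nu_S*\nu_S)-H(\nu_S)]\le n/M.$$
Convolution does not decrease entropy. Hence (4) gives subspaces $K_S$ with
$$\mathbb E\,H(\mu_S\bmod K_S)\le11n/M,\qquad\mathbb E\operatorname{codim}K_S\ge\kappa n/2.$$
Summing the first bound over the rows gives $H(E\bmod K_S\mid S)\le11tn/M$.

For each $K$, apply Lemma 5 to $E$ conditioned on $K_S=K$. Here $e=\log(1/\Pr(K_S=K))$. There are at most $2^{n^2}$ subspaces, so the mean of $e$ is at most $n^2=O(t)$. Averaging over $K$ gives
$$\frac{11tn}M\ge\frac\kappa2\,H(E\mid S)-O(t\sqrt n).$$
The choice of $M$ finishes the proof. $\square$

## 6. From one guess to exact recovery

**Proposition 7.** *Let $m/2\le n<m$, with $k=m-n=\Omega(m)$. Suppose that $g(t+2m,n)\ge2^{-k/40}$. Then the set of rows of a uniform $t\times m$ matrix can be recovered from its syndrome with probability $1-O(m^42^{-k/10})$.*

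*Proof.* For $J\subseteq[t]$, write $x_J=\sum_{j\in J}x_j$.

**Step 1: averaging over projections.** Call a function $b\ge0$ on $(t+1)\times n$ matrices $X=(z;E)$ a *guesser* if it is $\mathrm{GL}_n$-invariant and $\sum_zb(z;E)=1$ for every $E$. For uniform $X$ we have $\mathbb Eb^2\le\mathbb Eb=2^{-n}$. Put
$$\beta_J=\mathbb E[b\mid z=x_J]-2^{-n},\qquad G(c)=\sum_J\beta_J(-1)^{c_0+\sum_{j\in J}c_j}\quad(c\in\mathbb F^{t+1}).$$

Expand $b$ in the characters $(-1)^{\operatorname{tr}(M^{\mathsf T}X)}$. By invariance, the coefficient $\hat b(M)$ depends only on the column space of $M$.

Consider $M=u\xi^{\mathsf T}$ of rank one. If $u_0=0$, the coefficient vanishes, because $\sum_zb$ is constant. If $u$ is the indicator of $\{0\}\cup J$, the coefficient is $\beta_J/(2^n-1)$. Consequently
$$\sum_J\beta_J^2\le1,\qquad |G|\le1.\tag{10}$$
The first bound is Parseval's inequality. For the second, note that
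$$G(c)=(2^n-1)\big(\mathbb E[b\mid\text{first column}=c]-2^{-n}\big),$$
and that this conditional expectation lies in $[0,2^{1-n}]$.

For a $(t+1)\times m$ matrix $X$, define $F(X)=\mathbb E_\pi\,b(X\pi)$, where $\pi$ is a uniform $m\times n$ matrix of rank $n$. This averaging spreads the coefficients with a given $j$-dimensional column space evenly over all $m$-column matrices with that column space. It therefore multiplies their total squared mass by
$$\prod_{l<j}\frac{2^n-2^l}{2^m-2^l}\le2^{-kj}.$$
Separating ranks zero, one, and at least two, we obtain
$$F(X)=2^{-n}+\mathbb E_{\xi\in\mathbb F^m\setminus\{0\}}G(X\xi)+F_2(X),\qquad\mathbb EF_2^2\le2^{-2k-n}=2^{-m-k}.\tag{11}$$

Put $\tau=2^{-k/10}$ and $\mathcal J=\{J:|\beta_J|\ge\tau\}$. By (10),
$$|\mathcal J|\le\tau^{-2},\qquad\sum_{J\in\mathcal J}|\beta_J|\le\tau^{-1}.$$
Let $G'$ be $G$ with the terms of $\mathcal J$ removed. It has mean zero, and $|G'|\le2/\tau$. Put $F_1(X)=\mathbb E_{\xi\ne0}G'(X\xi)$.

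Expand $\mathbb EF_1^4$ as an average over quadruples $\xi_1,\dots,\xi_4$. There are three cases.

- If some $\xi_j$ lies outside the span of the others, the contribution is zero.
- Quadruples of rank three with sum zero have probability $O(2^{-m})$. Each contributes $\sum_{J\notin\mathcal J}\beta_J^4\le\tau^2$.
- The remaining quadruples have rank at most two. They have probability $O(2^{-2m})$, and each contributes $O(\tau^{-4})$.

Hence $\mathbb EF_1^4=O(\tau^22^{-m})$.

Put $p=g(t+2m,n)$ and $\zeta=p/(16m)$. Apply Markov's inequality and sum over the $2^m$ values of $z$. With probability $1-O(\tau^2\zeta^{-4})=1-O(m^42^{-k/10})$ over $E$, we have $|F_1|,|F_2|\le\zeta$ for every $z$. Also, the sums $x_J$ with $J\in\mathcal J\cup\{\varnothing\}$ are distinct, except with probability $O(\tau^{-4}2^{-m})=O(\tau^2)$.

The mean of $(-1)^{v\xi}$ over $\xi\ne0$ is $1$ if $v=0$, and $-1/(2^m-1)$ otherwise. On the events just described, (11) therefore gives, for all $z$,
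$$\begin{cases}|F(z;E)-(\beta_J+2^{-n})|\le3\zeta&\text{if }z=x_J\text{ with }J\in\mathcal J,\\ |F(z;E)|\le3\zeta&\text{otherwise.}\end{cases}\tag{12}$$

**Step 2: choosing the guesser.** We need a guesser that separates single rows from sums of several rows.

Put $T=t+2m$. In the model with $T$ rows in $\mathbb F^n$, let $\Gamma(\cdot,s)$ be the uniform law on the maximizers of $\mu_s$. Define
$$\alpha_w=\mathbb E\,\Gamma(x_1+\dots+x_w,S).$$
Then $\alpha_1=p$. The first bound in (10), applied to $\Gamma$ with $T$ rows, gives $\binom Tw(\alpha_w-2^{-n})^2\le1$. So $\alpha_w\le2^{1-m/2}$ for $m\le w\le T-m$.

Choose $\ell\in\{1,\dots,m\}$ maximizing $\alpha_\ell+8\zeta\ell$. Then
$$\alpha_\ell\ge p/2,\qquad\alpha_w\le\alpha_\ell-8\zeta\quad(\ell<w\le T-m).\tag{13}$$

Let $y$ be a uniform $2m\times n$ matrix with rows $y_j$, and define the guesser
$$b(z;E)=\mathbb E_y\,\Gamma\big(z+y_1+\dots+y_{\ell-1},\ S(E)+S(y)\big).$$
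For this guesser, $\beta_J+2^{-n}=\alpha_{\ell-1+|J|}$, and $\ell-1+|J|\le T-m$. All singletons belong to $\mathcal J$, since $p/2-2^{-n}\ge\tau$.

By (12) and (13), the rows of $E$ are exactly the nonzero $z$ with
$$F(z;E)\ge\alpha_\ell-4\zeta.$$
Finally, $F(z;E)$ depends on $E$ only through $S(E)$, because $S(E)$ determines every $S(E\pi)$. $\square$

## 7. Proof of Theorem 1

Assume $\varepsilon<1/2$, and put
$$t=\lfloor(1-\varepsilon)t^*(m)\rfloor,\qquad t_0=\lfloor(1-\varepsilon/2)t^*(m)\rfloor,\qquad\varepsilon'=\frac{\varepsilon}{16r},\qquad\gamma=\frac{\varepsilon'}{40}.$$

Since $0\le i(t_0,n)\le m$ for $n\le m$, telescoping gives an $n\in[(1-2\varepsilon')m,(1-\varepsilon')m]$ with
$$i(t_0,n)-i(t_0,n-1)\le C:=2/\varepsilon'.$$
For this $n$ we have $t_0+n\le(1-\varepsilon/4)t^*(n)$. By Proposition 3, $i(t_0+n,n)\ge\delta n$ for some $\delta=\delta(r,\varepsilon)>0$.

We claim that some $n'\le n$ with $n'=n-O(1)$ satisfies
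$$g(t+2m,n')\ge2^{-\gamma m}.\tag{14}$$
If $g(t_0,n)>2^{-\gamma n}$, take $n'=n$ and use monotonicity.

Otherwise, take $\kappa=\kappa(\delta,C)$ from Proposition 4. Then take $L$ from Proposition 6, with parameters $\kappa$ and $\varepsilon\gamma/8$. Applying these two propositions in turn gives $n'=n-O(1)$ and $t_1=t_0-o(t_0)$ such that a uniform $t_1\times n'$ matrix satisfies
$$H(E\mid S)\le\varepsilon\gamma t_0m/4.$$
By (2) and monotonicity, the left side is at least $(t_1-t-2m)\,h_1(t+2m,n')$. Also $t_1-t-2m\ge\varepsilon t_0/4$. So $h_1(t+2m,n')\le\gamma m$, which proves (14).

Since $m-n'\ge\varepsilon'm=40\gamma m$, Proposition 7 applies. The $t$ rows are distinct except with probability at most $t^22^{-m}$. So a function of the syndrome recovers all but a $2^{-\Omega(m)}$ fraction of the $t$-sets.

This function recovers at most one set with each syndrome. Hence only a $2^{-\Omega(m)}$ fraction of the $t$-sets share their syndrome with another $t$-set. Among the rest, at most
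$$\sum_{w<t}\binom Nw=O(t/N)\binom Nt$$
share it with a smaller set. Thus a random $t$-set is correctable with probability $1-2^{-\Omega(m)}$.

Subsets of correctable sets are correctable. Indeed, suppose $A'\subseteq A$ has the same syndrome as some $B\ne A'$ with $|B|\le|A'|$. Then $B\triangle(A\setminus A')$ differs from $A$, has the same syndrome, and is no larger. This extends the first assertion to all smaller sizes.

For the second assertion, there are at most $2^{D(m)}$ correctable sets. This is $o\big(\binom Nw\big)$ for $w=\lceil(1+\varepsilon)t^*(m)\rceil$. Larger sizes follow by passing to subsets.

Finally, let $p\le1/2$ have binary entropy at most $(1-\varepsilon)D(m)/N$. Then $pN\le(1-\varepsilon+o(1))t^*(m)$. So $\mathrm{BSC}(p)$ makes at most $(1-\varepsilon/2)t^*(m)$ errors with probability $1-o(1)$. Given their number, the errors form a uniform set, so minimum-distance decoding succeeds with probability $1-o(1)$. $\square$

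## 8. Proof of Theorem 2

We use a test-function form of Tietäväinen's dual-distance argument [12], restricted to correctable sets. The same restriction appears in decoded quantum interferometry [13]. Here we need the estimate for every target word.

Fix $\varepsilon>0$ and an integer $\ell\ge2$, and put $t=\lfloor(1-\varepsilon)t^*(m)\rfloor$. Let $f$ be any Boolean function on $\mathbb F^m$, and let $q$ be uniform in $\mathrm{RM}(r,m)$. Put
$$s_x=(-1)^{f(x)+q(x)},\qquad s_A=\prod_{x\in A}s_x,\qquad\Psi=\sum_xs_x=N-2\operatorname{dist}(f,q).$$
Then $\mathbb E\,s_As_B$ is $\pm1$ if $A$ and $B$ have the same syndrome, and $0$ otherwise. It equals $1$ if $A=B$.

For $t-\ell<w\le t$, let $\mathcal D_w$ be the family of correctable $w$-sets, and put
$$N_w=\binom Nw,\qquad P_w=N_w^{-1/2}\sum_{A\in\mathcal D_w}s_A,\qquad P=\sum_wP_w.$$
Correctable sets have distinct syndromes, so $\mathbb EP^2\le\ell$. For $w\le w'$,
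$$\mathbb E[\Psi P_wP_{w'}]=(N_wN_{w'})^{-1/2}\sum_{A\in\mathcal D_w}\sum_x\ \sum_{B\in\mathcal D_{w'}}\mathbb E\,s_{A\triangle\{x\}}s_B.$$
For each pair $(A,x)$, the innermost sum has absolute value at most $1$. There are three cases.

- **$w'-w$ is even.** The expression vanishes, because the syndrome includes the parity of the set.
- **$w'\ge w+3$.** Its absolute value is at most $N(N_w/N_{w'})^{1/2}=O(t^{3/2}N^{-1/2})=o(1)$.
- **$w'=w+1$.** Each pair with $A\cup\{x\}\in\mathcal D_{w+1}$ contributes $+1$. By closure under subsets and Theorem 1, there are $(w+1)|\mathcal D_{w+1}|=(1-o(1))NN_w$ such pairs. Only $o(NN_w)$ other pairs remain. So the expression equals $(1-o(1))\sqrt{tN}$.

Therefore
$$\max_q\Psi\ge\frac{\mathbb E[\Psi P^2]}{\mathbb EP^2}\ge\Big(2-\frac2\ell-o(1)\Big)\sqrt{tN},$$
uniformly in $f$. This gives $\rho(r,m)\le N/2-(1-1/\ell-o(1))\sqrt{tN}$. Since $\ell$ and $\varepsilon$ are arbitrary, the theorem follows. $\square$
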